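# Fujita's inequality g ≥ q in degree at least 11, and a sharp Castelnuovo–de Franchis inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fujita conjectured that the sectional genus of a quasi-polarized manifold $(X,L)$ is at least the irregularity of $X$. We prove this in every dimension $n$ when $L^n\ge 11$, and for surfaces when $L^2\ge4$. No section of $L$ is assumed to exist. In every degree and dimension we prove $q\le 11g$. The main tool is a sharp lower bound for the Hodge numbers $h^{k,0}$ of a compact Kähler manifold. If $q\ge n$ and there is no higher irrational pencil, it reads $h^{k,0}\ge\binom nk(q/n)^k$. The previously known bounds were linear in $q$.

## 1. Introduction

We work over $\mathbb C$. Manifolds are connected, and a *fibration* is a surjective holomorphic map with connected fibres. We write $q=q(X)=h^1(\mathcal O_X)$, and $a=a(X)$ for the dimension of the Albanese image.

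### 1.1 The sectional genus

Let $L$ be a nef and big line bundle on a projective manifold $X$ of dimension $n$. The sectional genus $g=g(X,L)$ is defined by
$$2g-2=(K_X+(n-1)L)\cdot L^{n-1}.$$
Fujita [Fuj] conjectured that $g\ge0$ and, more strongly, that $g\ge q$.

Beltrametti, Knutsen, Lanteri and Novelli [BKLN] proved $g\geq 0$ for rays-positive manifolds, and showed that $g\ge q$ fails if $L$ is not big. Höring [Hö1] proved $g\ge 0$ for all nef and big $L$; see also [An].

The inequality $g\ge q$ follows from the Lefschetz theorem when $L$ is globally generated. Fukuma proved it:

- for surfaces with $\kappa\le1$ or $h^0(L)>0$ [Fk1];
- for threefolds with $h^0(L)\ge2$ [Fk4];
- in several fibred situations, such as ample $L$ and $a=1$ [Fk2].

It has remained open even for surfaces of general type. So has Fukuma's conjecture that $K_X\cdot L\ge2q-4$ on surfaces with $\kappa\ge0$ [Fk3].

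We call $(X,L)$ *birationally a scroll over a curve* if some modification of $X$ fibres over a curve, and the general fibre has a birational morphism to $\mathbb P^{n-1}$ under which $L$ is the pull-back of $\mathcal O(1)$.

**Theorem A.** *Let $L$ be nef and big on a projective manifold $X$ of dimension $n\geq2$. Assume that $L^n\ge11$, or that $a\le2$ and $L^n\ge4$, or that $a\le 1$. Then:*

1. *$g(X,L)\ge q(X)$. If $q>0$, equality holds if and only if $(X,L)$ is birationally a scroll over a curve.*
2. *If $\kappa(X)\ge0$, then $K_X\cdot L^{n-1}\ge2(q-a)$.*

*With no assumption on $L^n$ or $a$, one has $q(X)\le 11\,g(X,L)$.*

In particular, both conjectures hold for surfaces with $L^2\ge4$. We do not settle Fujita's conjecture in the remaining degrees, which are $L^n\le10$ in general and $L^2\le3$ for surfaces.

### 1.2 Hodge numbers of irregular manifolds

Let $X$ be a compact Kähler manifold of dimension $n$. A *higher irrational pencil* is a meromorphic fibration of $X$ onto a projective manifold $Y$ with $0<\dim Y<n$ and $a(Y)=\dim Y<q(Y)$.

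For a surface without such a pencil, the Castelnuovo–de Franchis inequality states that $p_g\ge2q-3$. Du and Ling [DL] have just shown that equality is impossible for $q\geq 6$. In higher dimension, under hypotheses of the same kind, the known results include:

- $h^{k,0}\ge k(q-k)+1$ (Catanese [Cat]);
- $\chi(\omega_X)\ge q-n$ (Pareschi–Popa [PP]);
- $h^{2,0}\ge2(n-1)q-\binom{2n-1}2$ for $q\ge2n$ (González-Alonso [GA]);
- the inequalities of Lazarsfeld–Popa [LP] and Lombardi [Lo].

In fixed dimension all these bounds grow linearly in $q$.

In §3 we attach to $X$ rational numbers $\mu_1\ge\dots\ge\mu_a\ge1$ with sum $q$. They are the Harder–Narasimhan slopes of $H^0(\Omega_X^1)$, where the slope of a subspace is its dimension divided by its generic rank. For a product of curves of positive genus they are the genera.

**Theorem B.** *For every compact Kähler manifold $X$ and every $k$, the map $\bigwedge^kH^0(\Omega^1_X)\to H^0(\Omega^k_X)$ has rank at least the elementary symmetric function $e_k(\mu_1,\dots,\mu_a)$. Equality holds for products of curves.*

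**Corollary C.** *Let $X$ be a compact Kähler manifold of dimension $n$.*

1. *If $q\ge n$ and $X$ has no higher irrational pencil, then*
$$h^{k,0}(X)\ge\binom nk\Big(\frac qn\Big)^k,\qquad \chi(\omega_X)\ge\Big(\frac qn\Big)^n-n\Big(\frac qn\Big)^{n-1}.$$
2. *If $q\ge2$ and $X$ has no fibration onto a curve of genus $>q/2$, then $h^{2,0}(X)\ge q^2/4$.*

The exponents in (1) are optimal, as symmetric products of curves show. For surfaces, (2) replaces $p_g\ge2q-3$ by $p_g\ge q^2/4$. This contains the theorem of Du and Ling for $q\ge7$.

**Corollary D.** *Let $X$ be a compact Kähler manifold whose fundamental group does not surject onto a cocompact Fuchsian group. There is a constant $C$ such that $b_1(\widetilde X)\le C\sqrt{N}$ for every étale Galois cover $\widetilde X\to X$ of finite degree $N$. The exponent $1/2$ is optimal.*

For comparison, the theorems of Gromov [Gr] and Lück [Lü] give $b_1=o(N)$ along cofinal towers.

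**Method.** We choose a balanced metric on the space of 1-forms. We then bound the rank of a positive operator $Q$ from below by $(\operatorname{tr}Q)^2/\operatorname{tr}Q^2$. The pattern of rescaling and then comparing norms is borrowed from combinatorial rank bounds [Fo, BDWY]. The new point is that the Hodge index theorem controls $\operatorname{tr}Q^2$. Theorem A then follows using Severi-type inequalities and weak positivity.

## 2. Semistable spaces of 1-forms

Let $(X,\omega)$ be a compact Kähler manifold of dimension $n$. For a subspace $W\subset H^0(\Omega^1_X)$, let $W(x)\subset T_x^*X$ be its space of values at $x$. Put $\operatorname{rk}W=\max_x\dim W(x)$.

The *slope* of a nonzero subspace $V$ is $\mu=\dim V/\operatorname{rk}V$. We call $V$ *semistable* if $\dim W\le\mu\operatorname{rk}W$ for all $W\subset V$.

In this section $V$ is semistable of dimension $p$, rank $r$ and slope $\mu=p/r$.

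**Theorem 2.1.** *For $0\le k\le r$, the map $\bigwedge^kV\to H^0(\Omega_X^k)$ has rank at least $\binom rk\mu^k$.*

Given a Hermitian metric on $V$ and a subspace $U$ with orthonormal basis $(u_j)$, put
$$\theta_U=\sum_j i\,u_j\wedge\bar u_j,\qquad\theta=\theta_V,\qquad I=\int_X\theta^r\wedge\omega^{n-r}>0 .$$
The forms $\theta_U$ are closed and semipositive, so their classes are nef.

**Lemma 2.2.** *For every $\tau>1/p$ there is a Hermitian metric on $V$ such that*
$$\int_X i\,u\wedge\bar u\wedge\theta^{r-1}\wedge\omega^{n-r}\le\tau I\,|u|^2\qquad\text{for all }u\in V.\tag{1}$$

*Proof.* We use the argument of Kempf and Ness [KN]. Give $H^0(\Omega^r_X)$ the norm $\|\xi\|^2=\int i^{r^2}\xi\wedge\bar\xi\wedge\omega^{n-r}$. Let $T:\bigwedge^rV\to H^0(\Omega_X^r)$ be the wedge map. For $\sigma\in SL(V)$ put $T_\sigma=T\circ\bigwedge^r\sigma$.

We first show that $0$ is not in the closure of $\{T_\sigma\}$. Otherwise the Hilbert–Mumford criterion gives a basis $e_1,\dots,e_p$ and integers $w_1\ge\dots\ge w_p$ with sum zero, such that $\sum_{j\in J}w_j<0$ whenever $T(e_J)\ne0$. Put
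$$E_j=\langle e_1,\dots,e_j\rangle,\qquad J=\{j:\operatorname{rk}E_j>\operatorname{rk}E_{j-1}\}.$$
Then $|J|=r$ and $T(e_J)\neq0$. Semistability gives $\operatorname{rk}E_j\ge j/\mu$, with equality for $j=p$. Hence
$$\sum_{j\in J}w_j=\sum_{j<p}(w_j-w_{j+1})\operatorname{rk}E_j+w_pr\ \ge\ \frac1\mu\sum_{j=1}^pw_j=0,$$
a contradiction.

Fix an auxiliary metric on $V$. Let $S\ne0$ be a point of the orbit closure with minimal Hilbert–Schmidt norm. Consider the Hermitian form $B_S(u)=\|S(u\wedge\cdot)\|^2$. For any orthonormal basis $(v_j)$,
$$B_S(v_j)=\sum_{J\ni j}\|S(v_J)\|^2,\qquad\sum_jB_S(v_j)=r\|S\|^2 .$$
Differentiate the norm of $S$ along the subgroups $v_j\mapsto e^{tw_j}v_j$ with $\sum w_j=0$. By minimality, the numbers $B_S(v_j)$ are all equal. Thus $B_S(u)=\frac rp\|S\|^2|u|^2$.

For $T_\sigma$ close to $S$ we therefore have $B_{T_\sigma}(u)\le\tau r\|T_\sigma\|^2|u|^2$ for all $u$. Take the metric for which $(\sigma v_j)$ is orthonormal. Then $I=r!\,\|T_\sigma\|^2$, and the left side of (1) at $\sigma u$ equals $(r-1)!\,B_{T_\sigma}(u)$. This proves (1). ∎

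*Proof of Theorem 2.1.* Fix $\tau>1/p$ and a metric as in Lemma 2.2. On the dense open set where $\dim V(x)=r$, let $U_x\subset V$ be the orthogonal complement of the space of forms vanishing at $x$. Let $P_x$ be the orthogonal projection of $\bigwedge^kV$ onto $\bigwedge^kU_x$.

Expanding in an orthonormal basis of $U_x$ gives, for $\xi\in\bigwedge^kV$, the following identity at $x$:
$$i^{k^2}\xi\wedge\bar\xi\wedge\frac{\theta^{r-k}}{(r-k)!}=|P_x\xi|^2\,\frac{\theta^r}{r!}.\tag{2}$$
Let $\nu$ be the probability measure $\theta^r\wedge\omega^{n-r}/I$, and put
$$Q=\int_XP_x\,d\nu(x).$$
This operator is positive semidefinite with trace $\binom rk$. Its kernel is the kernel of the wedge map.

Fix $x$, and regard $\theta_{U_x}$ as a closed form on all of $X$. Put
$$s_j=\int_X\theta_{U_x}^{\,j}\wedge\theta^{r-j}\wedge\omega^{n-r}.$$
Then $s_0=I$, and $s_1\le r\tau I$ by (1). If $\xi$ runs through an orthonormal basis of $\bigwedge^kU_x$, then $\sum i^{k^2}\xi\wedge\bar\xi=\theta_{U_x}^k/k!$. Integrating (2) for these $\xi$ gives
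$$\operatorname{tr}(QP_x)=\binom rk\frac{s_k}{s_0}.$$

The $s_j$ are positive, because $\theta_{U_x}=\theta$ at $x$. They form a log-concave sequence by the Khovanskii–Teissier inequalities [De, §5]. Hence
$$s_k/s_0\le(s_1/s_0)^k\le(r\tau)^k.$$
Integrating over $x$ gives $\operatorname{tr}Q^2\le\binom rk(r\tau)^k$. By Cauchy–Schwarz,
$$\operatorname{rank}Q\ \ge\ \frac{(\operatorname{tr}Q)^2}{\operatorname{tr}Q^2}\ \ge\ \binom rk(r\tau)^{-k}.$$
Let $\tau\to1/p$. ∎

The following variant is needed only for the bound on $\chi$ in Corollary C.

**Proposition 2.3.** *If $r=n$, then $h^{n,0}(X)\ge\frac\mu n\,h^{n-1,0}(X)$.*

*Proof.* Keep the metric of Lemma 2.2. Give $H=H^0(\Omega_X^{n-1})$ the norm $\|\alpha\|^2=\int i^{(n-1)^2}\alpha\wedge\bar\alpha\wedge\theta$. Let $T:V\otimes H\to H^0(K_X)$ be the wedge map, and put $Q=T^*T$. Then $\operatorname{tr}Q=\dim H$.

If $A,B$ are nef classes with $A^n>nA^{n-1}B$, then $A-B$ is big [Po]. So by (1), the class of $n\tau\theta-iu\wedge\bar u$ is pseudo-effective for every unit vector $u\in V$. Pairing it with the closed positive form $i^{(n-1)^2}\alpha\wedge\bar\alpha$ gives
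$$\|u\wedge\alpha\|^2\le n\tau\|\alpha\|^2.$$
Since $\dim U_x=n$, Cauchy–Schwarz yields $\langle Qy,y\rangle\le n^2\tau|y|^2$ for all $y\in U_x\otimes H$.

Now $Q$ is an integral over $X$ of positive semidefinite operators $Q_x$ with image in $U_x\otimes H$. Therefore $\operatorname{tr}Q^2\le n^2\tau\operatorname{tr}Q$, and $\operatorname{rank}T\ge\dim H/(n^2\tau)$. Let $\tau\to1/p$. ∎

## 3. The Harder–Narasimhan tower

Now let $V\subset H^0(\Omega^1_X)$ be any nonzero subspace. Evaluating at a general point shows that
$$\operatorname{rk}(W+W')+\operatorname{rk}(W\cap W')\le\operatorname{rk}W+\operatorname{rk}W' .$$

We construct a filtration $0=W_0\subsetneq W_1\subsetneq\dots\subsetneq W_s=V$, writing $R_i=\operatorname{rk}W_i$ and $r_i=R_i-R_{i-1}$. Suppose that $W_{i-1}\neq V$ is given and that every strictly larger subspace of $V$ has larger rank. Let $m_i$ be the least number such that
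$$\dim W-\dim W_{i-1}\le m_i(\operatorname{rk}W-R_{i-1})\qquad\text{for all }W_{i-1}\subset W\subset V.\tag{3}$$
By the rank inequality above, the subspaces giving equality in (3) are closed under sums. Let $W_i$ be the largest one.

For $W\supsetneq W_i$ we then have $\dim W-\dim W_i<m_i(\operatorname{rk}W-R_i)$. So the construction continues, and
$$m_1>m_2>\dots>m_s\ge1,\qquad\dim W_i/W_{i-1}=m_ir_i .$$
The space $V$ is semistable exactly when $s=1$. Let $\ell\in\{s-1,s\}$ be the number of indices with $m_i>1$.

For $V=H^0(\Omega_X^1)$, the sequence $\mu_1,\dots,\mu_a$ of Theorem B lists each $m_i$ with multiplicity $r_i$.

The next statement is in the spirit of the generalized Castelnuovo–de Franchis theorem of [Cat].

**Proposition 3.1.** *There are a Kähler modification $X'\to X$ and fibrations*
$$X'\to Y_\ell\to\dots\to Y_1\to Y_0=\mathrm{pt},$$
*with $Y_i$ a projective manifold of dimension $R_i$, such that for $1\le i\le\ell$:*

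1. *$W_i$ consists exactly of the forms in $V$ that vanish on a general fibre of $X'\to Y_i$. These forms are pull-backs from $Y_i$.*
2. *On a very general fibre $F_i$ of $Y_i\to Y_{i-1}$, restriction identifies $W_i/W_{i-1}$ with a semistable subspace of $H^0(\Omega^1_{F_i})$ of rank $r_i=\dim F_i$ and slope $m_i$.*

*These properties hold for any choice of smooth birational models of the tower.*

*Proof.* (1) Let $\mathbb K_i$ be the field of meromorphic functions $y$ on $X$ with $dy(x)\in W_i(x)$ for general $x$. It contains $\mathbb K_{i-1}$. It is algebraically closed in the field of all meromorphic functions on $X$, which is finitely generated over $\mathbb C$. Choosing smooth projective models $Y_i$ of these fields and resolving the maps gives a tower of fibrations. Put $k=\dim Y_i\le R_i$.

Let $y_1,\dots,y_k$ be a transcendence basis of $\mathbb K_i$. Choose $u_1,\dots,u_{R_i-k}\in W_i$ completing $dy_1,\dots,dy_k$ to a basis of $W_i(x)$ for general $x$. By Cramer's rule, each $u\in W_i$ can be written
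$$u=\sum g_j\,dy_j+\sum f_j\,u_j$$
with meromorphic coefficients. All the forms $u$, $dy_j$, $u_j$ are closed. So if $\xi$ is a local vector field annihilated by $W_i$, then
$$0=\iota_\xi\,du=\sum\xi(g_j)\,dy_j+\sum\xi(f_j)\,u_j .$$
Thus $\xi(f_j)=0$, which means that $f_j\in\mathbb K_i$. Consequently the restriction of $W_i$ to a general fibre $G$ of $X'\to Y_i$ has dimension at most $R_i-k$.

Let $W'\subset W_i$ be the kernel of this restriction. A holomorphic 1-form on $G$ vanishes if and only if its cohomology class does. Hence $W'$ is the same for all smooth fibres, and so $\operatorname{rk}W'\le k$. By induction $W'\supset W_{i-1}$. Now (3) gives
$$R_i-k\ \ge\ \dim W_i-\dim W'\ \ge\ m_i(R_i-\operatorname{rk}W')\ \ge\ m_i(R_i-k).$$
Since $m_i>1$, we get $k=R_i$ and $W'=W_i$.

The space of all forms in $V$ vanishing on $G$ contains $W_i$ and has rank at most $R_i$. So it equals $W_i$. Such a form $u$ descends over the smooth locus of the fibration. The descended form extends holomorphically to $Y_i$: up to a constant it is the direct image of $u\wedge\omega'^{\,n-R_i}$, with $\omega'$ Kähler on $X'$, and this is a closed current of type $(1,0)$.

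(2) By (1), the kernel of the restriction of $W_i$ to $F_i$ is $W_{i-1}$. Consider the countably many subspaces $U=W_i\cap K$ that contain $W_{i-1}$, where $K\subset H^1(Y_i,\mathbb C)$ is defined over $\mathbb Q$.

At a general point $y$ of a very general fibre $F_i$, the space $W_{i-1}(y)$ is the conormal space of $F_i$, and $\dim U(y)=\operatorname{rk}U$. Hence for each such $U$,
$$\operatorname{rk}(U|_{F_i})=\operatorname{rk}U-R_{i-1}.\tag{4}$$
Taking $U=W_i$ gives the asserted rank and slope.

Suppose that $W_i|_{F_i}$ is not semistable. The first step of its filtration then has slope $>m_i>1$. By (1), applied to $F_i$, this step is the kernel of a pull-back to a compact Kähler manifold. Its preimage in $W_i$ is therefore one of the subspaces $U$. Then (4) contradicts (3). ∎

*Proof of Theorem B.* Take $V=H^0(\Omega_X^1)$. Let $A_i$ be the graded algebra of holomorphic forms generated by $W_i$, and let $A_i(t)$ be its Poincaré polynomial. It suffices to prove the coefficientwise inequality
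$$A_i(t)\ \ge\ A_{i-1}(t)\,(1+m_it)^{r_i}.$$
If $m_i=1$, then $W_i$ is obtained from $W_{i-1}$ by adding $r_i$ forms that are independent modulo $W_{i-1}(x)$ at a general point $x$. The inequality is then clear.

Let $m_i>1$. Choose homogeneous elements $\varphi_b\in A_i$ whose restrictions form a basis of $A_i|_{F_i}$. They remain independent on nearby fibres. By Theorem 2.1, at least $\binom{r_i}km_i^k$ of them have degree $k$. So it suffices to show that they are independent over $A_{i-1}$.

Suppose that $\sum\beta_b\wedge\varphi_b=0$ with $\beta_b\in A_{i-1}$ not all zero. Let $k$ be the largest degree of a $\varphi_b$ with $\beta_b\ne0$. Contracting with $k$ vectors tangent to the fibre $F_y$ over $y\in Y_{i-1}$ gives
$$\sum_{\deg\varphi_b=k}\beta_b(y)\otimes\varphi_b|_{F_y}=0.$$
So these $\beta_b$ vanish on an open set, a contradiction.

Finally, let $X$ be a product of curves of genera $g_1\ge g_2\ge\cdots$, with $V=\bigoplus V_j$. Filter a subspace $W$ by its intersections with $V_1\oplus\dots\oplus V_j$. A nontrivial $j$-th step raises the rank by at least one and the dimension by at most $g_j$. Hence $\dim W\le g_1+\dots+g_{\operatorname{rk}W}$. It follows that the $\mu_j$ are the positive genera, and equality holds by the Künneth formula. ∎

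*Proof of Corollary C.* (1) If $H^0(\Omega^1_X)$ were not semistable of rank $n$, we would have $m_1>1$ and $R_1<n$. Then $X\dashrightarrow Y_1$ would be a higher irrational pencil. So §2 applies with $\mu=q/n$, which gives the first inequality.

By Green and Lazarsfeld [GL], since $a=n$, the complex $(H^\bullet(\mathcal O_X),\wedge v)$ is exact in degrees $<n$ for general $v\in H^1(\mathcal O_X)$. Thus
$$\chi(\omega_X)\ge\max(0,\,h^{n,0}-h^{n-1,0}).$$
Now apply Proposition 2.3 and the bound $h^{n,0}\ge\mu^n$.

(2) If $\mu_1>q/2$, then $r_1=1$ and $Y_1$ is a curve of genus $\mu_1\geq 2$. The map $X\dashrightarrow Y_1$ is then holomorphic, contrary to the hypothesis. So $\mu_1\le q/2$, and
$$h^{2,0}\ge\tfrac12\Big(q^2-\sum\mu_j^2\Big)\ge\tfrac12(q^2-q\mu_1)\ge q^2/4 .\qquad∎$$

*Proof of Corollary D.* We may assume that $\tilde q=q(\widetilde X)\ge2$. Suppose that $\mu_1(\widetilde X)>\tilde q/2$. The resulting fibration $\widetilde X\to Y_1$ onto a curve of genus $\ge2$ is canonical, hence equivariant under the Galois group. So $\pi_1(X)$ acts on the universal cover of $Y_1$ through a group containing $\pi_1(Y_1)$ with finite index. This is excluded by the hypothesis.

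As in the previous proof, we conclude that $h^{2,0}(\widetilde X)\ge\tilde q^2/4$. Thus
$$b_1(\widetilde X)^2\le8\,b_2(\widetilde X)\le8cN,$$
where $c$ is the number of 2-cells in a triangulation of $X$.

For optimality take $X=(B\times B\times S)/\mathbb Z_2$. Here $B$ is a curve of genus 2, and the involution swaps the two copies of $B$ and acts freely on a K3 surface $S$. Every image of $\pi_1(X)=\pi_1(B)\wr\mathbb Z_2$ in $PSL_2(\mathbb R)$ is virtually abelian, because centralizers of nontrivial elements there are abelian. If $B'\to B$ is an étale Galois cover of degree $m$, then $B'\times B'\times S\to X$ is Galois of degree $2m^2$ and has $b_1>4m$. ∎

## 4. Canonical volumes of the fibres

From now on $X$ is projective and $V=H^0(\Omega^1_X)$. By Proposition 3.1(1), $W_i=H^0(\Omega^1_{Y_i})$ for $i\le\ell$.

We use three known results.

**(a)** If $F$ has maximal Albanese dimension and $\dim F=r$, then every line bundle $M$ on $F$ satisfies
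$$\operatorname{vol}(M)\ge r!\min_{P\in\operatorname{Pic}^0F}h^0(M\otimes P).$$
This is due to Barja [Ba] for nef $M$, and to Barja–Pardini–Stoppino [BPS] in general.

**(b)** A surface $F$ of general type and maximal Albanese dimension satisfies $\operatorname{vol}(K_F)\ge4\chi(\mathcal O_F)$ (Pardini [Pa]).

**(c)** A subvariety of an abelian variety that is invariant under no positive-dimensional subtorus has generically finite Gauss map (Griffiths–Harris [GH, §4]).

**Proposition 4.1.** *For $i\le \ell$, the very general fibre $F_i$ is of general type, and*
$$\frac{\operatorname{vol}(K_{F_i})}{r_i!}\ \ge\ c_i\Big(\frac{m_i-1}2\Big)^{r_i}.$$
*Here $c_i=4$ if $r_i=1$; $c_i=8$ if $i=1$ and $r_1=2$; and $c_i=3$ otherwise.*

*Proof.* Write $F,r,m$ for $F_i,r_i,m_i$. If $r=1$, then $F$ is a curve of genus at least $m$, and the claim is clear. Assume $r\ge2$.

Let $\bar F$ be the image of $F$ in $\operatorname{Alb}(Y_i)$, translated to contain $0$. Let $B$ be the abelian subvariety it generates. Then $W_i|_F=H^0(\Omega^1_B)$, so $\dim B=mr$. The map $F\to\bar F$ is generically finite.

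Suppose that $\bar F$ is invariant under a subtorus $B'$ of dimension $b>0$. Then $H^0(\Omega^1_{B/B'})$ has dimension $mr-b$ and rank $r-b$ on $F$. Since $m>1$, this contradicts semistability. By (c), the Gauss map is therefore generically finite. It is given by a subsystem of $|K_F|$, so the canonical map of $F$ is generically finite too.

A nondegenerate variety of dimension $\ge2$ in $\mathbb P^{N-1}$ imposes at least $N+(N-1)+(N-2)$ conditions on quadrics, as one sees by cutting twice with general hyperplanes. Applying this to the canonical image, and using Theorem 2.1, we get
$$h^0(2K_F)\ge3\,(p_g(F)-1)\ge3(m^r-1)\ge3(m-1)^r .$$

Since $F$ is of general type, Nadel vanishing for asymptotic multiplier ideals [La, §11.2] gives
$$h^0(2K_F+P)=\chi\big(\mathcal O_F(2K_F+P)\otimes\mathcal J(\|K_F\|)\big)\qquad\text{for all }P\in\operatorname{Pic}^0F.$$
This number does not depend on $P$. So (a) yields $2^r\operatorname{vol}(K_F)\ge3\,r!\,(m-1)^r$.

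If $i=1$ and $r=2$, then $F=Y_1$ has irregularity $2m$. Hence $\chi(\mathcal O_F)\ge m^2-2m+1$, and (b) gives $\operatorname{vol}(K_F)\ge4(m-1)^2$. ∎

## 5. Proof of Theorem A

If $q=0$, assertion (2) is trivial and the others are Höring's theorem $g\ge0$ [Hö1]. Assume $q>0$, and put $d=L^n$.

### 5.1 Models and degrees

Let $Z$ be a smooth model of the Stein factorization of the Albanese map, so that $\dim Z=a$. Since $Y_\ell$ has maximal Albanese dimension, $Z$ dominates $Y_\ell$. We obtain a tower of fibrations of projective manifolds
$$X'\xrightarrow{\ h\ }Z\to Y_\ell\to\dots\to Y_0 .$$

We choose the models so that *no prime divisor of $X$ maps to a subset of codimension $\ge2$ in $Z$ or in any $Y_i$*. For a single map this is achieved by flattening [Vi, Lemma 7.3]. The property survives further blow-ups of the target, so we can choose $Y_1,\dots,Y_\ell,Z,X'$ in this order.

We write $L$ also for its pull-backs. For a $\mathbb Q$-divisor $D$ on any birational model of a member of the tower, put
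$$\deg D=D\cdot L^{n-1},$$
computed after pulling back to a sufficiently high model of $X$. Effective divisors have nonnegative degree. An ample divisor on $Z$ has positive degree. Also
$$2g-2=\deg K_{X'}+(n-1)d.$$

Let $f:Y\to B$ be a morphism in the tower. If a divisor $E\subset Y$ has $\operatorname{codim}f(E)\ge2$, then $\deg E=0$. Indeed, by our choice of models its pull-back to $X'$ is exceptional over $X$.

**Lemma 5.1.** *Let $f:Y\to B$ be a morphism in the tower, with very general fibre $F$ of dimension $r$. Let $(Y,\Delta)$ be klt, and put $D=K_{Y/B}+\Delta$.*

1. *If $\kappa(D|_F)\ge0$, then $\deg D\ge0$.*
2. *If $D|_F$ is big and $\varepsilon>0$, there is a nef $\mathbb Q$-divisor $N$ on a modification of $Y$ such that $\deg N\le\deg D+\varepsilon$, and $N^r\ge\operatorname{vol}(D|_F)-\varepsilon$ on the general fibre.*

*Proof.* Choose $k$ such that $kD$ is Cartier and $H^0(kD|_F)\neq0$. In case (2), require also that the moving self-intersection number of $|kD|_F|$ be at least $k^r(\operatorname{vol}(D|_F)-\varepsilon)$. This is possible by [La, Theorem 11.4.11].

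The sheaf $\mathcal E=f_*\mathcal O_Y(kD)$ is weakly positive ([Vi]; [Cam, Theorem 4.13]; [Fjn, Theorem 1.1]). This means that, given an ample $H$ on $B$ and an integer $\alpha>0$, there is $\beta>0$ such that $(S^{\alpha\beta}\mathcal E)^{**}\otimes\mathcal O(\beta H)$ is generically generated by global sections.

The sheaf $\mathcal E$ is locally free outside a set of codimension $\geq 2$. So these sections give sections of
$$M=k\alpha\beta D+\beta f^*H+E$$
for some effective $E$ with $\operatorname{codim}f(E)\ge2$. The restriction of $H^0(M)$ to $F$ contains all products of $\alpha\beta$ sections of $kD|_F$.

Resolve the base locus of $|M|$, and let $N$ be the moving part divided by $k\alpha\beta$. Then
$$0\le\deg N\le\deg D+\frac{\deg H}{k\alpha}.$$
In case (2), $N$ has the required self-intersection on the fibre by our choice of $k$. Both assertions follow by taking $\alpha$ large. ∎

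### 5.2 The contribution of the Albanese image

Put $\delta=4$ if $a\le2$ and $\delta=11$ otherwise. Put $\lambda=\min(1,d/\delta)$.

**Proposition 5.2.** $\deg K_Z\ge2\lambda(q-a)$.

*Proof.* The general fibre of $Z\to Y_\ell$ has maximal Albanese dimension, so it has a nonzero canonical form. Lemma 5.1 gives
$$\deg K_Z\ge\sum_{i=1}^\ell x_i,\qquad\text{where }x_i=\deg K_{Y_i/Y_{i-1}}\ge0 .$$

*Step 1: a product inequality.* This is a weighted form of Kawamata's product formula for volumes [Zh, Appendix].

Fix $j\le\ell$, and write $R=R_j$ and $v_i=\operatorname{vol}(K_{F_i})$. For $i\le j$ and small $\varepsilon$, let $N_i$ be given by Lemma 5.1(2) for $K_{Y_i/Y_{i-1}}$. For real numbers $t_i>0$, the class $N=\sum_{i\le j}t_iN_i$ is nef on a model of $Y_j$. Keeping one term of the multinomial expansion and using the projection formula, we get
$$N^R\ \ge\ R!\prod_{i\le j}\frac{t_i^{r_i}(v_i-\varepsilon)}{r_i!}.$$

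The restriction of $L$ to a general fibre of $X'\to Y_j$ is nef and big. Its top self-intersection is therefore a positive integer. So the Khovanskii–Teissier inequality gives
$$(\deg N)^R\ \ge\ (N^R\cdot L^{n-R})\,d^{R-1}\ \ge\ N^R\,d^{R-1}.$$
Letting $\varepsilon\to0$, we obtain
$$\Big(\sum_{i\le j}t_ix_i\Big)^R\ \ge\ R!\,d^{R-1}\prod_{i\le j}\frac{t_i^{r_i}v_i}{r_i!}.$$

This holds for all $t_i>0$, so every $x_i$ is positive. Take $t_i=r_i/x_i$, and put
$$y_i=\frac{x_i}{2\lambda\,r_i(m_i-1)}.$$
By Proposition 4.1 and the inequality $d^{R-1}\ge\lambda^R\delta^{R-1}$,
$$\prod_{i\le j}y_i^{r_i}\ \ge\ \frac{R!}{R^R}\,\frac{\delta^{R-1}}{4^R}\prod_{i\le j}c_i .\tag{5}$$

*Step 2: the right side of (5) is at least $1$.*

- If $R=1$, then $c_1=4$ and the right side equals $1$.
- If $R=2$, then $\prod c_i\ge8$ and the right side is at least $\delta/4\ge1$.
- If $R\ge3$, then $\delta=11$ and the right side is at least $\phi(R)=\frac3{11}\frac{R!}{R^R}\big(\frac{11}4\big)^R$.

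In the last case $\phi(R)>1$, because $\phi(2)=33/32$ and
$$\frac{\phi(R+1)}{\phi(R)}=\frac{11/4}{(1+1/R)^R}>1 .$$

*Step 3: summation.* We have shown that $\sum_{i\le j}r_i\log y_i\ge0$ for every $j\le \ell$. The numbers $m_i-1$ are positive and decreasing. So summation by parts gives
$$\sum_{i\le\ell}r_i(m_i-1)(y_i-1)\ \ge\ \sum_{i\le\ell}(m_i-1)\,r_i\log y_i\ \ge\ 0 .$$
Hence $\sum x_i\ge2\lambda\sum r_i(m_i-1)=2\lambda(q-a)$. ∎

### 5.3 The contribution of the Albanese fibres

The use of Hilbert polynomials and weak positivity here follows [Fuj] and [Hö2]. Let $G$ be a very general fibre of $h$, and put $e=\dim G=n-a$. Then
$$2g-2=\deg K_Z+\deg(K_{X'/Z}+eL)+(a-1)d.\tag{6}$$

We first note that for every integer $t>0$,
$$\kappa(K_G+tL|_G)\ge0\quad\Longrightarrow\quad\deg(K_{X'/Z}+tL)>0.\tag{7}$$
Indeed, $L$ is nef and big, so Kodaira's lemma gives $tL\sim_{\mathbb Q}\Delta+\eta\,h^*H$ with $(X',\Delta)$ klt, $H$ ample on $Z$ and $\eta>0$. Now apply Lemma 5.1(1).

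There are two cases.

**Case I: $\kappa(K_G+eL|_G)\ge0$.** This includes $e=0$. By Lemma 5.1 and (7), $\deg(K_{X'/Z}+eL)\ge0$, and the inequality is strict if $e>0$.

**Case II: $\kappa(K_G+eL|_G)=-\infty$.** Then $e\ge1$. Since $L|_G$ is big, $h^0(K_G+tL|_G)=0$ for $1\le t\le e$. By semicontinuity the same holds on a general fibre. By [Fuj, Theorem 2.2] (see also [Hö2, §2]), this vanishing implies that there is a birational morphism $G\to\mathbb P^e$ under which $L|_G$ is the pull-back of $\mathcal O(1)$. In particular $h^0(K_G+(e+1)L|_G)=1$, and (7) gives
$$\deg(K_{X'/Z}+(e+1)L)>0.\tag{8}$$

Case II needs more care when $a\le2$.

**Lemma 5.3.** *Let $T\to C$ be a fibration of a projective manifold of dimension $e+1\geq 2$ onto a curve, and let $L$ be nef and big on $T$. Suppose the general fibre is as in Case II. Then*
$$\chi(K_T+tL)=\binom{t-1}e\Big(\frac{L^{e+1}}{e+1}\,t+g(C)-1\Big),$$
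*and $g(T,L)=g(C)=q(T)$.*

*Proof.* The general fibre is rational, so all holomorphic forms on $T$ come from $C$. Thus $q(T)=g(C)$ and $\chi(\mathcal O_T)=1-g(C)$.

By Kawamata–Viehweg vanishing, the polynomial $\chi(K_T+tL)$ vanishes at $t=1,\dots,e$. Its leading coefficient is $L^{e+1}/(e+1)!$, and its value at $0$ is $(-1)^e(g(C)-1)$. These data determine it.

By Riemann–Roch, the coefficient of $t^e$ is $K_T\cdot L^e/(2\cdot e!)$. Comparing with the formula gives $K_T\cdot L^e+eL^{e+1}=2g(C)-2$. ∎

**Lemma 5.4.** *In Case II with $a=2$, one has $\deg(K_{X'/Z}+(e+1)L)\ge d$.*

*Proof.* The sheaf $\mathcal G=h_*\mathcal O(K_{X'}+(e+1)L)$ is torsion-free of rank one on the surface $Z$. So it agrees with a line bundle $\mathcal O(K_Z+M)$ outside a finite set. Over the complement of this set, evaluation gives a nonzero section of $K_{X'/Z}+(e+1)L-h^*M$. Therefore
$$\deg(K_{X'/Z}+(e+1)L)\ \ge\ \deg M=M\cdot\gamma,\qquad\text{where }\gamma=h_*(L^{n-1}).$$

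Let $C$ be a general member of a very ample system on $Z$, and put $T=h^{-1}(C)$. The higher direct images of $\mathcal O(K_{X'}+(e+1)L)$ vanish by the relative Kawamata–Viehweg theorem. Hence
$$\chi(K_T+(e+1)L|_T)=\chi(\mathcal G(C))-\chi(\mathcal G)=M\cdot C+g(C)-1 .$$
By Lemma 5.3, the left side equals $\gamma\cdot C+g(C)-1$. Thus $M\equiv\gamma$, and it remains to show that $\gamma^2\ge d$.

The class $\gamma$ is nef, and $\gamma\cdot H>0$ for $H$ ample. For nef $N$ on $Z$, the Khovanskii–Teissier inequality gives $(\gamma\cdot N)^2\ge d\,N^2$. Taking $N=\gamma+\varepsilon H$ yields
$$(\gamma^2+\varepsilon\,\gamma\cdot H)^2\ge d\,(\gamma^2+2\varepsilon\,\gamma\cdot H).$$
For small $\varepsilon$ this rules out $\gamma^2=0$. Letting $\varepsilon\to0$ then gives $\gamma^2\ge d$. ∎

### 5.4 Conclusion

**Suppose $a=1$.** Then $Z$ is a curve of genus $q$, and
$$\deg K_Z=(2q-2)(L^{n-1}\cdot G)\ge2q-2.\tag{9}$$
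In Case I we have $e=n-1>0$, so (6) gives $g>q$. In Case II, $(X,L)$ is birationally a scroll over a curve. Every such pair has $g=q$ by Lemma 5.3.

**Suppose $a\ge2$.** Combine (6) and Proposition 5.2 with Case I, or with (8) and Lemma 5.4 in Case II. In both cases we obtain
$$2g-2\ \ge\ 2\lambda(q-a)+\max(1,a-2)\,d.\tag{10}$$
Under the hypotheses of Theorem A we have $\lambda=1$.

- If $a=2$ and $d\ge4$, then (10) gives $2g-2\ge2q$.
- If $a\ge3$ and $d\ge11$, then (10) gives $2g-2\ge2q+9a-22>2q$.

In both cases $g>q$. Together with the case $a=1$, this proves (1).

If $\kappa(X)\ge0$, then $\kappa(G)\ge0$, so $\deg K_{X'/Z}\ge0$ by Lemma 5.1. Hence $K_X\cdot L^{n-1}\ge\deg K_Z$. Now (2) follows from Proposition 5.2, or from (9) when $a=1$.

Finally, let $d\geq 1$ be arbitrary. If $a\le1$, we already know that $g\ge q$. If $a\ge2$, use $d\ge2\lambda$ and $\lambda\ge1/11$ in (10). This gives
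$$g\ge1+\frac{q-2}{11}>\frac q{11}.$$
Theorem A is proved. ∎

**Remark.** When $H^0(\Omega^1_X)$ is semistable of rank $n$, the proof uses only that $L$ is a nef class of large volume. An argument of this kind cannot cover degree one. On $C\times C$, with fibre classes $F_1$ and $F_2$, the real class $L=(F_1+F_2)/\sqrt2$ has $L^2=1$ and $K\cdot L=\sqrt2\,(q-2)$. This violates $K\cdot L+L^2\ge2q-2$ for large $q$. So a proof of the full conjecture must make further use of the integrality of $L$.
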